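\documentclass[a4paper,11pt]{article}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\usepackage[capitalize]{cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\corr}{corr}
\DeclareMathOperator{\run}{run}
\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calI}{\mathcal{I}}

\title{Time--Space Tradeoffs for Branching Programs\\ and Directional Derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

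\begin{abstract}
A branching program with time $T$ and space $S$ is a graph on $2^S$ nodes that decides every input after at most $T$ queries. We prove new lower bounds in this model by extending the method of directional derivatives, which Gryaznov, Pudl\'ak and Talebanfard (CCC'22) developed for read-once programs. We obtain two results.
\begin{itemize}
\item {\bf Time--space tradeoffs.} We give an explicit Boolean function for which unrestricted branching programs, even randomized ones with bounded error, need time
\[
T=\Omega\left(n\cdot\frac{\log(n/S)}{\log\log(n/S)}\right).
\]
The previous bound, due to Beame, Saks, Sun and Vee (JACM'03), has the square root of this fraction. Our tradeoff follows from an average-case bound with tiny correlation. We obtain the same improvement for element distinctness, for deterministic programs and for randomized programs with error at most $S/n$.

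\item {\bf Read-$k$ programs.} We give an explicit Boolean function for which nondeterministic and randomized syntactic read-$k$ programs need size $2^{n/2^{O(\sqrt k)}}$. This is superpolynomial up to $k=\Omega(\log^2n)$, whereas the bound of Borodin, Razborov and Smolensky (1993) stops at $k=O(\log n)$.
\end{itemize}
\end{abstract}

\section{Introduction}

A basic goal of complexity theory is to show that an explicit problem cannot be solved with little time and little memory at once. Branching programs are the standard model for this question, since they capture every sequential algorithm with random access to a read-only input (see \cite{Weg00,Juk12} for introductions). For problems with many outputs, such as sorting, nearly quadratic tradeoffs go back to Borodin and Cook~\cite{BC82}. For problems with one output bit, the known lower bounds on time are barely superlinear.

\bigskip
\noindent{\bf Tradeoffs for decision problems.}
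Beame, Jayram and Saks~\cite{BJS01} proved that an explicit Boolean function needs exponential size when the time is $(1+\epsilon)n$. Ajtai obtained superlinear time bounds for space $o(n)$, first for element distinctness~\cite{Ajt02} and then for a Boolean function~\cite{Ajt05}. Beame, Saks, Sun and Vee~\cite{BSSV03} extended both results to randomized programs with small error and strengthened them to
\begin{equation}\label{eq:bssv}
T=\Omega\left(n\sqrt{\frac{\log(n/S)}{\log\log(n/S)}}\right).
\end{equation}
To our knowledge, \eqref{eq:bssv} has not been improved since, either for an explicit Boolean function or for element distinctness. More is known for certain other functions whose variables range over large domains: the time bound is then $\Omega(n\log(n/S))$~\cite{BJS01,BSSV03}, and $\Omega(n\log^2n)$ for $S=n^{1-\epsilon}$ over very large domains~\cite{BV02}. Those proofs record which variables a computation skips, and they pay for this record with the many bits held by each skipped variable. A Boolean variable holds too few bits.

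\bigskip
\noindent{\bf Read-$k$ programs.}
A program is syntactically read-$k$ if no path of its graph tests a variable more than $k$ times. Exponential lower bounds were proved by Okol'nishnikova~\cite{Oko93} and by Borodin, Razborov and Smolensky~\cite{BRS93}, and for randomized programs by Sauerhoff~\cite{Sau98}. The bound in~\cite{BRS93} has the form $2^{n/2^{O(k)}}$, and we know of no superpolynomial bound for an explicit Boolean function with $k=\omega(\log n)$. For \emph{oblivious} programs, which read the variables in an order fixed in advance, Babai, Nisan and Szegedy~\cite{BNS92} can handle time $\Omega(n\log^2n)$.

\bigskip
\noindent{\bf Directional derivatives.}
Gryaznov, Pudl\'ak and Talebanfard~\cite{GPT22} studied read-once programs with linear queries. When two paths of such a program merge, the program treats two parallel affine subspaces alike. It therefore cannot approximate a function $f$ whose derivatives $f(x+a)+f(x)$ are nearly balanced on large subspaces. They turned this into an average-case bound by double counting pairs of merged paths, and they showed that the trace of a product of three field elements is such a function. Later work~\cite{CL23,Li23,LZ24} gave nearly optimal bounds for their strongly read-once model. We apply the idea to programs that may read their variables many times.

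\subsection{Our contributions}

We construct a Boolean function, computable in polynomial time, for which every bounded-error randomized branching program satisfies
\begin{equation}\label{eq:main}
T=\Omega\left(n\cdot\frac{\log(n/S)}{\log\log(n/S)}\right)
\end{equation}
(\cref{cor:tradeoff}). In particular, space $n^{1-\epsilon}$ requires time $\Omega(n\log n/\log\log n)$. The underlying statement is an average-case one: programs with time $kn$ and space $n/k^{O(k)}$ have correlation at most $2^{-n/k^{O(k)}}$ with an explicit polynomial of degree $O(\log k)$ (\cref{thm:average}). We also prove \eqref{eq:main} for element distinctness, with error at most $S/n$ (\cref{cor:ed}). These results come within a factor $\log\log(n/S)$ of the large-domain bound $\Omega(n\log(n/S))$, but they do not reach it.

\bigskip
\noindent{\bf Unbalanced rectangles.}
As in \cite{BRS93,BJS01,Ajt05,BSSV03}, we cut a computation into segments and look for two sets of variables, $I$ and $J$, that no segment reads together. This yields a rectangle on which the program is constant. The difficulty is that changing the values on either set changes which variables of the other set are read. In~\cite{BSSV03} the two sets have the same size and both effects are kept small, at the cost of a factor $k^{O(k^2)}$ for time $kn$.

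We keep only one of the effects small. We make $J$ larger than $I$ by a factor of order $k^2$, so that its values can pay for a complete description of $I$. The segments that read $I$ are so few that they touch only a tiny part of $J$, and the values on $I$ can pay for a description of that part. The cost drops to $k^{O(k)}$.

These rectangles are useless against the quadratic forms of \cite{Ajt05,BSSV03}, because $|I|+1$ constraints on the $J$-side remove all dependence of a quadratic form on that side. Here the idea of~\cite{GPT22} enters. We regard the assignments to $I$ as merged paths, that is, as directions in which the input can be shifted. We then build a function for which sums of $2k^2$ shifted copies, rather than two, are balanced. The double counting of pairs becomes a computation of a high moment.

For read-$k$ programs we iterate the derivative about $\sqrt k$ times, and we use the trace of a product of as many field elements. This gives size $2^{n/2^{O(\sqrt k)}}$ (\cref{thm:readk}), and so brings read-$k$ programs to the range $k=\Omega(\log^2n)$ known for oblivious ones.

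\subsection{Branching programs}

A \emph{branching program} $\calP$ over a finite alphabet $\Sigma$ is a directed acyclic graph such that:
\begin{itemize}
\item there is one source, and each sink carries an output $0$ or $1$;
\item each other node reads one of the variables $x_1,\dots,x_n$ and has one outgoing edge for each value in $\Sigma$.
\end{itemize}
An input $x\in\Sigma^n$ leads from the source to a sink, whose output is $\calP(x)$. The \emph{size} of $\calP$ is its number of nodes, its \emph{space} is the logarithm of its size, and its \emph{time} is the largest number of steps taken by an input. The program is \emph{Boolean} if $\Sigma=\{0,1\}$.

\begin{definition}[Randomized program]
A \emph{randomized} program is a distribution over branching programs. Its time and space are the maxima over the support. It computes $f$ with error $\delta$ if $\Pr[\calP(x)\ne f(x)]\le\delta$ for every $x$.
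\end{definition}

\begin{definition}[Nondeterministic and read-$k$ programs]
A \emph{nondeterministic} program is a directed acyclic graph with a source and a target, in which some edges are labeled by literals. It accepts $x\in\{0,1\}^n$ if $x$ satisfies all literals on some path from the source to the target. Its size is its number of edges. A program, deterministic or not, is \emph{read-$k$} if every directed path tests each variable at most $k$ times.
\end{definition}

\section{Notation and basic facts}

Logarithms are to base $2$. We use the following notation.
\begin{itemize}
\item For $U\subseteq[n]$, the space $\F_2^U$ consists of the vectors in $\F_2^n$ that are zero outside $U$.
\item For $f,g\colon\F_2^n\to\F_2$ and nonempty $R\subseteq\F_2^n$,
\[
\bias(f|_R)=\Bigl|\E_{x\in R}(-1)^{f(x)}\Bigr|,\qquad
\corr(f,g)=\Bigl|\E_{x\in\F_2^n}(-1)^{f(x)+g(x)}\Bigr|.
\]
\item The derivative of $f$ in direction $a$ is $D_af(x)=f(x+a)+f(x)$.
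\end{itemize}

\subsection{Finite fields}

We identify $\F_2^t$ with $\F_{2^t}$ by a linear isomorphism. The field can be constructed in time polynomial in $t$~\cite{Sho90}. The trace $\Tr\colon\F_{2^t}\to\F_2$ is linear, and $y\mapsto\Tr(\beta y)$ is balanced for every $\beta\neq0$. The next fact is the usual distance argument for BCH codes.

\begin{proposition}\label{prop:bch}
Let $u_1,\dots,u_{2K}\in\F_{2^t}$ satisfy $\sum_iu_i^{2j-1}=0$ for $j=1,\dots,K$. Then every field element occurs an even number of times among the $u_i$.
\end{proposition}
\begin{proof}
By repeated squaring, $\sum_iu_i^e=0$ for all $1\le e\le2K$. The vectors $(u,u^2,\dots,u^{2K})$ of at most $2K$ distinct nonzero elements $u$ are linearly independent, by the Vandermonde determinant. So each nonzero element occurs an even number of times. As $2K$ is even, so does zero.
\end{proof}

\subsection{Small-bias sets}

A sequence of vectors in $\F_2^t$ is \emph{$\epsilon$-biased} if, for every nonzero linear form $\lambda$, the average of $(-1)^{\lambda(c)}$ over its members $c$ has absolute value at most $\epsilon$~\cite{NN93}.

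\begin{proposition}[\cite{ABNNR92}]\label{prop:bias}
There is a constant $c_0$ such that, for every $t$ and $0<\epsilon<1/2$, an $\epsilon$-biased sequence in $\F_2^t$ of length at most $c_0t/\epsilon^3$ can be constructed in time polynomial in $t/\epsilon$.
\end{proposition}

\begin{lemma}\label{lem:map}
If $n\ge c_0t/\epsilon^3$, one can construct in time polynomial in $n$ a linear map $L\colon\F_2^n\to\F_2^t$ such that $L(\F_2^U)$ has codimension at most $\log(1/\epsilon)$ whenever $|U|\ge4\epsilon n$.
\end{lemma}
\begin{proof}
Repeat the sequence of \cref{prop:bias} cyclically to obtain the $n$ columns of $L$. The indicator of a subspace of codimension $\ell$ is the average of $(-1)^{\lambda}$ over the $2^\ell$ forms $\lambda$ that vanish on it. Hence the subspace contains at most a fraction $2^{-\ell}+\epsilon$ of the sequence, and at most $2n(2^{-\ell}+\epsilon)$ columns. The subspace $L(\F_2^U)$ contains at least $4\epsilon n$ columns, so it has $2^{-\ell}\ge\epsilon$.
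\end{proof}

\section{Unbalanced rectangles}\label{sec:rect}

In this section we show that a fast program with small space is constant on many large rectangles. Throughout \cref{sec:rect,sec:function,sec:average}, $k$ and $n$ are integers with
\[
k\ge k_0,\qquad n\ge k^{200k},
\]
where $k_0$ is a sufficiently large absolute constant. We set
\[
r=k^7,\qquad \mu=\frac1{4k^{14k}},\qquad m=\left\lfloor\frac n{k^{50k}}\right\rfloor,\qquad K=k^2,\qquad M=2Km.
\]
The \emph{blocks} are the first $\lfloor n/M\rfloor$ consecutive intervals of length $M$ in $[n]$. There are at least $n/(2M)$ and at most $k^{50k}$ of them.

\begin{definition}[Large rectangle]
Let $I,J\subseteq[n]$ be disjoint, let $A\subseteq\Sigma^I$ and $B\subseteq\Sigma^J$, and let $\rho$ assign the remaining variables. The set $A\times B\times\{\rho\}$ is a \emph{rectangle} with \emph{legs} $I,J$ and \emph{sides} $A,B$. It is \emph{large} if $|I|=m$, the leg $J$ lies inside one block, $|J|\ge0.99M$, and
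\[
|A|\ge2^{-m/100}|\Sigma|^{|I|},\qquad |B|\ge2^{-M/100}|\Sigma|^{|J|}.
\]
\end{definition}

\begin{theorem}\label{thm:rect}
Let $\calI$ be a family of $m$-subsets of $[n]$ such that every set of at least $\mu n$ indices contains a member of $\calI$. Let $\calP$ be a branching program over $\Sigma$ with time at most $kn$ and space $S\le n/k^{100k}$. Then all but a fraction $2^{-n/k^{90k}}$ of $\Sigma^n$ can be partitioned into large rectangles, each with first leg in $\calI$, on each of which $\calP$ is constant.
\end{theorem}
\begin{proof}
Put $h=\lceil kn/r\rceil\le2kn/r$. For a node $v$ and an input $x$, let $\run(v,x)$ be the path that $x$ follows from $v$ for $h$ steps, or until it meets a sink. Given $x$, let $v_0$ be the source and let $v_j$ be the last node of $\run(v_{j-1},x)$, for $j\in[r]$. These $r$ runs are the \emph{segments} of $x$, and $v_r$ is a sink. For $G\subseteq[r]$, let $U_G(x)$ be the set of indices that are read in no segment $j\notin G$.

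At least $n/2$ indices are read in at most $2k$ segments. Each of them belongs to $U_G(x)$ for some $G$ of size $2k$, and there are at most $r^{2k}=1/(4\mu)$ such sets $G$. Thus
\begin{equation}\label{eq:popular}
\text{for every $x$ there is a $G$ with $|G|=2k$ and $|U_G(x)|\ge2\mu n$.}
\end{equation}

We want to find such a $G$ from a little information about each segment separately. Let $z_1,\dots,z_\lambda\in[n]$ be independent and uniform, where $\lambda=\lfloor m/(1000r)\rfloor$. Let $G(x)$ be the first set of size $2k$ that maximizes the number of $i$ with $z_i\in U_G(x)$. Call $x$ \emph{lost} if $|U_{G(x)}(x)|<\mu n$. If the sample estimates every $|U_G(x)|/n$ to within $\mu/2$, then $x$ is not lost, by \eqref{eq:popular}. Since $\lambda\mu^2/2\ge n/k^{79k}$, Hoeffding's inequality shows that each $x$ is lost with probability at most
\[
2r^{2k}e^{-\lambda\mu^2/2}\le2^{-n/k^{80k}}.
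\]
Fix a sample for which at most this fraction of the inputs is lost.

The \emph{record} of $x$ lists, for every segment $j$:
\begin{itemize}
\item its last node $v_j$;
\item the set of $i\in[\lambda]$ such that the segment reads $z_i$;
\item for every block, the number of indices of that block which the segment reads.
\end{itemize}
We have $\lambda r\le m/1000$. Both $Sr$ and $rk^{50k}\log(n+1)$ are at most $m/4000$, the latter because $k^{100k}\le\sqrt n$. So the number of records is at most
\begin{equation}\label{eq:records}
\Bigl(2^S\cdot2^\lambda\cdot(n+1)^{k^{50k}}\Bigr)^r\le2^{m/400}.
\end{equation}

Fix a record that occurs, and let $X$ be the set of inputs that have this record and are not lost. The record determines the nodes $v_j$, the output of $\calP$, and $G=G(x)$. The segments in $G$ make at most $2kh\le4k^2n/r$ reads. We may therefore fix, from the record alone, a block $W$ in which they read at most $\gamma M$ indices, where $\gamma=8k^2/r=8/k^5$.

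With these nodes fixed, we consider $\run(v_{j-1},x)$ for \emph{every} $x\in\Sigma^n$. We call this run \emph{inner} if $j\in G$ and \emph{outer} otherwise. Let $U(x)$ be the set of indices read by no outer run, and let $Q(x)$ be the set of indices in $W$ read by some inner run. If $|U(x)|\ge\mu n$, let $I(x)$ be the first member of $\calI$ contained in $U(x)$, and put
\[
J(x)=W\setminus\bigl(Q(x)\cup I(x)\bigr).
\]
An input belongs to $X$ exactly when each of its $r$ runs matches the record and $|U(x)|\ge\mu n$. For $x\in X$ we have $|Q(x)|\le\gamma M$, and so $|J(x)|\ge M-\gamma M-m\ge0.99M$.

A run does not depend on variables that it does not read. This gives two facts, of the kind also used in \cite{Ajt05,BSSV03}.
\begin{itemize}
\item[(a)] Changing $x$ on $I(x)$ preserves the outer runs, and hence $U(x)$ and $I(x)$.
\item[(b)] Changing $x$ on $W\setminus Q(x)$ preserves the inner runs, and hence $Q(x)$.
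\end{itemize}
Call $x,y\in X$ \emph{equivalent} if they have the same sets $I$ and $Q$, hence the same $J$, and they agree outside $I\cup J$.

\begin{claim}
Every equivalence class is a rectangle with legs $I,J$.
\end{claim}
\begin{proof}
Let $x,y$ be equivalent, and let $w$ agree with $x$ outside $J$ and with $y$ on $J$. Then $w$ differs from $y$ only on $I$, so it has the outer runs of $y$ by (a). It has the inner runs of $x$ by (b). Therefore $w\in X$, $I(w)=I$ and $Q(w)=Q$, and $w$ is in the same class.
\end{proof}

It remains to show that few inputs lie in classes with a small side.

\begin{claim}\label{clm:first}
The classes with $|A|<2^{-m/100}|\Sigma|^m$ cover at most a fraction $2^{m/400-m/100}$ of $\Sigma^n$.
\end{claim}
\begin{proof}
For $x\in X$, consider the subcube of all inputs that agree with $x$ outside $I(x)$. By (a), any two of these subcubes are equal or disjoint. Within one of them, points of $X$ with the same $Q$ are equivalent. The binary entropy function satisfies $H(\gamma)\le2\sqrt\gamma$, so the number of possible sets $Q$ is at most
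\[
2^{H(\gamma)M}\le2^{4\sqrt8\,m/\sqrt k}\le2^{m/400}.
\]
A class that meets the subcube meets it in exactly $|A|$ of its $|\Sigma|^m$ points. Summing over $Q$ and over the subcubes proves the claim.
\end{proof}

\begin{claim}\label{clm:second}
The classes with $|B|<2^{-M/100}|\Sigma|^{|J|}$ cover at most a fraction $2^{M/400-M/100}$ of $\Sigma^n$.
\end{claim}
\begin{proof}
For $x\in X$, consider the subcube of all inputs that agree with $x$ outside $W\setminus Q(x)$. By (b), any two of these subcubes are equal or disjoint, and $Q$ is constant on each. Fix one of them and a set $I\in\calI$, and let $J=W\setminus(Q\cup I)$. Split the subcube into smaller subcubes in which only $J$ is free. In each of these, the points of $X$ with first leg $I$ belong to one class, and there are at most $|B|$ of them. So the classes in question with first leg $I$ cover at most a fraction $2^{-M/100}$ of the subcube. Finally, the number of choices of $I$ is at most
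\[
\binom nm\le(2ek^{50k})^m\le2^{M/400},
\]
since $M=2k^2m$.
\end{proof}

All other classes are large rectangles on which $\calP$ is constant. By \eqref{eq:records} and \cref{clm:first,clm:second}, the fraction of inputs that they leave uncovered, over all records, is at most
\[
2^{-n/k^{80k}}+2^{m/400}\bigl(2^{m/400-m/100}+2^{M/400-M/100}\bigr)
\le2^{-n/k^{80k}}+2\cdot2^{-m/200}\le2^{-n/k^{90k}}.\qedhere
\]
\end{proof}

\section{Balanced sums of shifts}\label{sec:function}

We now construct a Boolean function that is nearly balanced on the rectangles of \cref{thm:rect}. Let $t=2m$, so that $M=Kt$. Define $\varphi\colon\F_{2^t}\times\F_{2^t}^K\to\F_2$ by
\[
\varphi(u,y)=\Tr\Bigl(\sum_{j=1}^Ky_j\,u^{2j-1}\Bigr).
\]
A derivative is a sum of two shifted copies of a function. The next lemma treats $2K$ copies.

\begin{lemma}\label{lem:shifts}
Let $(\alpha_i,\beta_i)\in\F_{2^t}\times\F_{2^t}^K$ for $i\in[2K]$, and suppose that some value occurs an odd number of times among the $\alpha_i$. Then $\sum_{i=1}^{2K}\varphi(u+\alpha_i,y+\beta_i)$ is a balanced function of $(u,y)$.
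\end{lemma}
\begin{proof}
Fix $u$. Up to an additive constant, the function equals
\[
\Tr\Bigl(\sum_{j=1}^Ky_j\sum_{i=1}^{2K}(u+\alpha_i)^{2j-1}\Bigr).
\]
By \cref{prop:bch}, some inner sum is nonzero. Hence the function is balanced in $y$.
\end{proof}

We feed $\varphi$ with two linear maps. The first, $L\colon\F_2^n\to\F_{2^t}$, is the map of \cref{lem:map} for $\epsilon=\mu/4$. It exists because $c_0t/\epsilon^3=O(n/k^{8k})\le n$. The second, $\Phi\colon\F_2^n\to\F_2^M=\F_{2^t}^K$, adds up the restrictions of its argument to all blocks. Our hard function is
\[
f_{n,k}(x)=\varphi(Lx,\Phi x).
\]
It can be evaluated in polynomial time from $k$ and $x$. Its degree over $\F_2$ is at most $2+2\log k$, since each exponent $2j-1$ has at most $1+\log K$ ones in binary.

Let $\calI$ be the family of $m$-sets $I$ such that $L$ is injective on $\F_2^I$. If $|U|\ge\mu n$, then $L(\F_2^U)$ has dimension at least $t-\log(4/\mu)\ge m$, and so $U$ contains a member of $\calI$. Thus $\calI$ satisfies the hypothesis of \cref{thm:rect}.

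The following proof extends the double counting of~\cite{GPT22} to higher moments. Moments are used in a similar way in Raz's extractor for two unbalanced sources~\cite{Raz05}.

\begin{theorem}\label{thm:function}
If $R\subseteq\F_2^n$ is a large rectangle with first leg in $\calI$, then $\bias(f_{n,k}|_R)\le2^{-m/3}$.
\end{theorem}
\begin{proof}
View $A$ as a subset of $\F_2^I$, and view $B\times\{\rho\}$ as a set $B'$ of vectors that vanish on $I$. Then $R=A+B'$, with $|A|\ge2^{0.99m}$ and $|B'|\ge2^{0.98M}$. Write $\Lambda=(L,\Phi)$. The members of $B'$ differ only inside one block, so $\Lambda$ is injective on $B'$. For $w\in\F_{2^t}\times\F_{2^t}^K$ put
\[
\psi(w)=\E_{a\in A}(-1)^{\varphi(w+\Lambda a)}.
\]
By Jensen's inequality and injectivity,
\[
\bias(f_{n,k}|_R)^{2K}\le\E_{b\in B'}\psi(\Lambda b)^{2K}\le\frac{2^{t+M}}{|B'|}\,\E_w\psi(w)^{2K}.
\]
Expanding the power gives
\[
\E_w\psi(w)^{2K}=\E_{a_1,\dots,a_{2K}\in A}\ \E_w(-1)^{\sum_i\varphi(w+\Lambda a_i)}.
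\]
Since $L$ is injective on $A$, \cref{lem:shifts} shows that the inner expectation is zero unless the $a_i$ can be matched in equal pairs. There are at most $(2K)^K$ matchings, and each of them works with probability $|A|^{-K}$. Therefore
\[
\bias(f_{n,k}|_R)^{2K}\le2^{t+0.02M}(2K)^K2^{-0.99Km}=(2K)^K2^{2m-0.95Km}\le(2K)^K2^{-0.9Km}.
\]
The bias is thus at most $\sqrt{2K}\,2^{-0.45m}\le2^{-m/3}$.
\end{proof}

Every rectangle is a sumset. So if constant correlation suffices, the sumset extractor of Li~\cite{Li23} can replace $f_{n,k}$. Chattopadhyay and Liao~\cite{CL23} used sumset extractors in this way against read-once programs.

\section{Average-case lower bounds}\label{sec:average}

\subsection{Boolean programs}

\begin{theorem}\label{thm:average}
Let $k\ge k_0$ and $n\ge k^{200k}$. Every Boolean branching program $\calP$ with time at most $kn$ and space at most $n/k^{100k}$ satisfies
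\[
\corr(f_{n,k},\calP)\le2^{-n/k^{100k}}.
\]
\end{theorem}
\begin{proof}
Apply \cref{thm:rect} with the family $\calI$ of \cref{sec:function}. On each rectangle $\calP$ is constant, and $f_{n,k}$ has bias at most $2^{-m/3}$ by \cref{thm:function}. Adding the uncovered inputs, the correlation is at most $2^{-m/3}+2^{-n/k^{90k}}\le2^{-n/k^{100k}}$.
\end{proof}

One function serves for all values of the space. Define $F_n\colon\{0,1\}^n\to\{0,1\}$ as follows. The first $\lceil\log\log n\rceil$ bits encode an integer $k$, and the remaining $n'$ bits form a vector $x$. The value is $f_{n',k}(x)$ if $k\ge k_0$ and $k^{200k}\le n'$, and is $0$ otherwise.

\begin{corollary}\label{cor:tradeoff}
The function $F_n$ is computable in polynomial time. There is a constant $c>0$ such that every randomized program that computes $F_n$ with error $1/3$, in time $T$ and space $1\le S\le cn$, has
\[
T\ge c\,n\cdot\frac{\log(n/S)}{\log\log(n/S)}.
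\]
\end{corollary}
\begin{proof}
Let $k$ be the largest integer with $k^{200k}\le n'/S$. Then $k=\Theta(\log(n/S)/\log\log(n/S))$ and $k<\log n$. Also $k\ge k_0$ if $c$ is small enough. Set the first bits to encode $k$. By averaging, some deterministic program in the support has correlation at least $1/3$ with $f_{n',k}$. \Cref{thm:average} now gives $T>kn'\ge kn/2$.
\end{proof}

\subsection{Element distinctness}

Let $\Sigma=[n^2]$. The function $\mathrm{ED}_n\colon\Sigma^n\to\{0,1\}$ equals $1$ when all entries of its input are distinct.

\begin{theorem}\label{thm:ed}
Let $k\ge k_0$ and $n\ge k^{200k}$. Every branching program with time at most $kn$ and space at most $n/k^{100k}$ differs from $\mathrm{ED}_n$ on more than a fraction $k^{-200k}$ of the inputs.
\end{theorem}
\begin{proof}
Let $Z(x)$ count the pairs $i<j$ with $x_i=x_j$. For uniform $x$ these events are pairwise independent, so $\E Z<1/2$ and $\E Z^2<3/4$. In particular, more than half of the inputs have distinct entries. We may assume that the program $\calP$ errs on at most a tenth of the inputs. Apply \cref{thm:rect} with $\calI$ the family of all $m$-sets. The rectangles on which $\calP=1$ then cover at least a third of $\Sigma^n$.

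Consider one such rectangle. Let $p$ be the distribution of $a_i$ for uniform $a\in A$ and $i\in I$. Define $p'$ from $B$ and $J$ in the same way. By concavity and subadditivity of entropy,
\[
H(p)\ge\frac{\log|A|}{|I|}\ge\log|\Sigma|-\frac1{100},\qquad
H(p')\ge\frac{\log|B|}{|J|}\ge\log|\Sigma|-\frac1{99}.
\]
By Pinsker's inequality, both distributions are within statistical distance $0.08$ of uniform. Hence $\sum_v\min(p(v),p'(v))\ge0.84$, and the Cauchy--Schwarz inequality gives $\sum_vp(v)p'(v)\ge1/(2n^2)$. Counting only collisions between $I$ and $J$, we see that the average of $Z$ over the rectangle is at least $|I||J|/(2n^2)$. Therefore
\[
\E[Z\cdot\calP]\ge\frac13\cdot\frac{0.99\,mM}{2n^2}=0.33\,\frac{k^2m^2}{n^2}\ge k^{-100k}.
\]
On the other hand, $\E[Z\cdot\calP]^2\le\E Z^2\cdot\Pr[\calP=1\text{ and }Z>0]$. The program errs on this last event, so its error exceeds $k^{-200k}$.
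\end{proof}

\begin{corollary}\label{cor:ed}
There is a constant $c>0$ such that every deterministic program for $\mathrm{ED}_n$, and every randomized one with error at most $S/n$, that uses time $T$ and space $1\le S\le cn$ has
\[
T\ge c\,n\cdot\frac{\log(n/S)}{\log\log(n/S)}.
\]
\end{corollary}
\begin{proof}
Let $k$ be the largest integer with $k^{200k}\le n/S$. Some deterministic program in the support errs on at most a fraction $S/n\le k^{-200k}$ of the inputs. So $T>kn$ by \cref{thm:ed}.
\end{proof}

\section{\texorpdfstring{Read-$k$ programs}{Read-k programs}}

The parameters of this section are independent of the earlier ones. For $k\ge2$, put
\[
p=\lceil\sqrt k\rceil,\qquad \epsilon=2^{-2p-3},\qquad r=13kp\cdot16^p,\qquad \ell=\left\lfloor\frac{\epsilon^3n}{c_0p}\right\rfloor.
\]
We assume that $n\ge r$ and $\ell\ge2p(2p+3)$, which holds once $n\ge2^{C\sqrt k}$ for a large constant $C$. Let $L\colon\F_2^n\to\F_{2^\ell}^p$ be the map of \cref{lem:map} with $t=p\ell$, and define
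\[
g_{n,k}(x)=\Tr(u_1u_2\cdots u_p),\qquad\text{where }(u_1,\dots,u_p)=Lx.
\]
This is the function of~\cite{GPT22} with $p$ factors in place of three, applied after $L$. The role of $L$ is to make it hard for all large sets of variables at once. We need this because different paths may read the variables in different orders.

Call a set \emph{simple} if it is an intersection of sets $C_j\subseteq\F_2^n$ with the following properties. Membership in $C_j$ depends only on the variables in some set $Y_j$ of size at most $n/r+1$, and each variable lies in at most $k$ of the $Y_j$. The next lemma is due to Borodin, Razborov and Smolensky. We include its proof.

\begin{lemma}[\cite{BRS93}]\label{lem:brs}
The inputs accepted by a nondeterministic read-$k$ program with at most $s$ edges, $s\ge2$, form a union of at most $s^{kr}$ simple sets. If every input is consistent with at most one path from the source to the target, these sets are disjoint.
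\end{lemma}
\begin{proof}
Let $X(u,v)$ be the set of variables that occur on paths from $u$ to $v$. Follow a path from the source $u_0$ to the target $\tau$. Given $u_{j-1}$, let $e_j=(v_j,u_j)$ be the first later edge with $|X(u_{j-1},u_j)|>n/r$, and stop when there is none. Call the resulting sequence $e_1,\dots,e_\nu$ the \emph{signature} of the path. Paths between consecutive nodes of $u_0,\dots,u_\nu,\tau$ can be concatenated. So each variable lies in at most $k$ of the sets $X(u_{j-1},u_j)$ and $X(u_\nu,\tau)$. It follows that $\nu<kr$, and there are at most $s^{kr}$ signatures.

Fix a signature. An input is consistent with a source--target path through $e_1,\dots,e_\nu$ exactly when the following hold. For each $j$ it is consistent with $e_j$ and with some path from $u_{j-1}$ to $v_j$, and it is consistent with some path from $u_\nu$ to $\tau$. The $j$th condition depends on at most $n/r+1$ variables, all in $X(u_{j-1},u_j)$. The last condition depends on at most $n/r$ variables, all in $X(u_\nu,\tau)$. So these inputs form a simple set. Finally, every source--target path through $e_1,\dots,e_\nu$ has this signature, since $X(u,v)$ only grows as $v$ moves along a path. This gives disjointness.
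\end{proof}

The random coloring and the repeated use of Cauchy--Schwarz below follow~\cite{BNS92}, as does the extension to non-oblivious programs over large domains in~\cite{BV02}. The comparison of biases on subspaces is standard for analytic rank; see~\cite{Lov19}.

\begin{lemma}\label{lem:simple}
Every simple set $C$ satisfies $\bigl|\E_x(-1)^{g_{n,k}(x)}1_C(x)\bigr|\le2^{-\ell/2^{p+1}}$.
\end{lemma}
\begin{proof}
Give each set $Y_j$ an independent uniform color from $[p]$. Let $U_c$ be the set of variables that lie in no $Y_j$ of color $c$. Then
\[
\E|U_c|\ge(1-1/p)^kn\ge4^{-p}n=8\epsilon n.
\]
The events that two distinct variables lie in $U_c$ are independent unless the variables share some $Y_j$. So the variance of $|U_c|$ is at most $n(1+2kn/r)\le3kn^2/r$. By Chebyshev's inequality,
\[
\Pr\bigl[|U_c|<4\epsilon n\bigr]\le12k\cdot16^p/r<1/p.
\]
Fix a coloring with $|U_c|\ge4\epsilon n$ for all $c$. Then $1_C=h_1\cdots h_p$, where $h_c$ takes values in $\{0,1\}$ and is invariant under shifts from $V_c=\F_2^{U_c}$.

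For any such $h_c$ and any $g\colon\F_2^n\to\F_2$ we have
\begin{equation}\label{eq:cs}
\Bigl|\E_x(-1)^{g(x)}\prod_{c=1}^ph_c(x)\Bigr|^{2^p}\le\E_{d_1\in V_1,\dots,d_p\in V_p}\ \E_x(-1)^{D_{d_1}\cdots D_{d_p}g(x)}.
\end{equation}
To see this, put $\Gamma=(-1)^g\prod_{c\ge2}h_c$. By invariance and Cauchy--Schwarz,
\[
\bigl(\E_xh_1(x)\Gamma(x)\bigr)^2=\Bigl(\E_xh_1(x)\E_{d\in V_1}\Gamma(x+d)\Bigr)^2\le\E_{d\in V_1}\E_x\Gamma(x)\Gamma(x+d).
\]
For $p=1$ this is \eqref{eq:cs}. In general, $\Gamma(x)\Gamma(x+d)$ is $(-1)^{D_dg(x)}$ times the functions $h_c(x)h_c(x+d)$ for $c\ge2$, which are still invariant under $V_c$. Jensen's inequality and induction on $p$ give \eqref{eq:cs}.

Now take $g=g_{n,k}$ and write $w_c=Ld_c$. The $p$-fold derivative of $u_1\cdots u_p$ is the permanent of the matrix with rows $w_1,\dots,w_p$, which in characteristic two is its determinant. So the right side of \eqref{eq:cs} equals
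\[
\beta(H_1,\dots,H_p)=\E_{w_1\in H_1,\dots,w_p\in H_p}(-1)^{\Tr\det(w_1,\dots,w_p)},\qquad H_c=L(V_c).
\]
By \cref{lem:map}, each $H_c$ has codimension at most $2p+3$ over $\F_2$. For any $c'$, the number $\beta$ is the probability, over the other rows, that the linear form $w_{c'}\mapsto\Tr\det$ vanishes on $H_{c'}$. Choosing $c'\ne c$, we see that replacing $H_c$ by the whole space decreases $\beta$ by a factor of at most $2^{2p+3}$.

When every $H_c$ is the whole space, $\beta$ is the probability that all cofactors of the first row vanish. This means that $w_2,\dots,w_p$ are linearly dependent over $\F_{2^\ell}$, which has probability at most $\sum_{j=0}^{p-2}2^{\ell(j-p)}\le2^{-\ell}$. Altogether, the right side of \eqref{eq:cs} is at most $2^{p(2p+3)-\ell}\le2^{-\ell/2}$.
\end{proof}

\begin{theorem}\label{thm:readk}
There is a constant $C$ such that the following holds for all $k\ge2$ and $n\ge2^{2C\sqrt k}$. Let $N=n/2^{C\sqrt k}$.
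\begin{enumerate}
\item Every nondeterministic read-$k$ program for $g_{n,k}$ has size greater than $2^N$.
\item Every deterministic read-$k$ program of size at most $2^N$ has correlation at most $2^{-N}$ with $g_{n,k}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $\eta=2^{-\ell/2^{p+1}}$. We have $\ell\ge n/2^{O(\sqrt k)}$ and $2^{p+3}kr=2^{O(\sqrt k)}$. So, for a large enough $C$, our assumptions on $n$ hold, $N\ge1$, and $\eta\le2^{-4krN}$. In both parts the program has at most $2^{N+1}$ edges. By \cref{lem:brs}, its accepted inputs are the union of at most $2^{2krN}$ simple sets. The whole space is simple, so $g_{n,k}$ has bias at most $\eta$ by \cref{lem:simple}.

\medskip\noindent1.
Suppose that a nondeterministic program of size at most $2^N$ computes $g_{n,k}$. The function equals $1$ on each of the simple sets, so each has density at most $\eta$ by \cref{lem:simple}. The program then accepts a fraction at most $2^{-2krN}<1/4$ of the inputs. But $g_{n,k}$ equals $1$ on a fraction at least $(1-\eta)/2\ge1/4$.

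\medskip\noindent2.
Here the simple sets are disjoint, so $(-1)^{\calP}$ is $1$ minus twice the sum of their indicators. The correlation is at most $\eta+2\cdot2^{2krN}\eta\le2^{-N}$.
\end{proof}

By averaging, the second part also applies to distributions over read-$k$ programs.

\begin{corollary}
For every $\delta>0$ there is a $c>0$ such that, for large $n$ and $k=\lfloor c\log^2n\rfloor$, the polynomial-time computable function $g_{n,k}$ requires size $2^{n^{1-\delta}}$ for nondeterministic read-$k$ programs and for randomized read-$k$ programs with error $1/3$.
\end{corollary}

\section{Conclusion}

We close with three questions that our arguments leave open.
\begin{itemize}
\item \emph{The remaining factor.} Can the $\log\log(n/S)$ in \eqref{eq:main} be removed? It arises because the inner runs must form a $1/\mathrm{poly}(k)$ fraction of all runs, rather than a constant fraction.
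\item \emph{Element distinctness.} Does \cref{cor:ed} hold for constant two-sided error?
\item \emph{Larger $k$.} Prove a superpolynomial bound for read-$k$ programs with $k=\omega(\log^2n)$. Our proof stops at this point because $p$ applications of Cauchy--Schwarz lose a factor $2^p$ in the exponent.
\end{itemize}

\end{document}
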